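\documentclass[twoside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\def\mC{{\mathbb C}}
\def\mP{{\mathbb P}}
\def\mQ{{\mathbb Q}}
\def\mR{{\mathbb R}}
\def\mZ{{\mathbb Z}}
\def\cO{{\mathcal O}}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[The order of $H_1$ of a surface of general type with $p_g=0$]
{The order of $H_1$ of a complex surface of general type with $p_g=0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14J29; Secondary 14C22, 14H40}
\keywords{surface of general type, torsion group, theta function}

\maketitle

Park, Park and Shin~\cite{PPS} added $\mZ/2\mZ$ to the list of groups that occur as the first homology of a minimal surface of general type with $p_g=0$ and $K^2=3$. Many other groups have been realized~\cite{BCP}, but the largest possible order has been known only for $K^2=1$ and $2$. In this paper we prove one inequality which is valid for all $K^2$ and contains these two classical cases. We then determine the largest order for $K^2=3$ and $4$.

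The idea is to restrict the torsion line bundles to a curve of arithmetic genus $g=K^2+1$ which is numerically canonical. By Riemann--Roch, all of them except one or two lie on a theta divisor. The matrix $\theta(x-y)\theta(x+y+c)$, with $x$ and $y$ in the torsion group, is therefore almost diagonal, while the addition formula bounds its rank by $2^g$. The curve is usually rigid and may be non-reduced, and we have to make the argument work in this generality. Our results are as follows.

\begin{theorem}\label{thm-main}
Let $S$ be a minimal complex surface of general type such that $H_1=H_1(S;\mZ)$ is finite, as is always the case when $p_g=0$. Let $e$ be the exponent of $H_1$. Then
\[
|H_1|\le 2^{K^2+1},
\]
unless $p_g=0$ and $e$ is odd. In that case $(1-1/e)\,|H_1|\le 2^{K^2+1}$.
\end{theorem}

\begin{theorem}\label{thm-sharp}
The largest order of $H_1$ among minimal complex surfaces of general type with $p_g=0$ and $K^2=1,2,3,4$ is $5,9,16,32$, respectively.
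\end{theorem}

\subsubsection*{Remark}
The values $5$ and $9$ are due to Miyaoka, Reid and Xiao, and they hold even for the algebraic fundamental group; see~\cite{BCP}, and~\cite{MLP} for the range $K^2<3\chi$. Bauer, Catanese and Pignatelli~\cite{BCP} ask whether $p_g=0$ and $K^2=3$ imply $|\pi_1|\le16$. Theorem~\ref{thm-sharp} settles this for the abelianization. General bounds for the torsion were obtained by Kweon~\cite{Kw} and by Gu~\cite{Gu}. Gu's bound is $(768\gamma^5(\gamma+2))^\gamma$, where $\gamma$ is the genus of a very ample curve. Theta functions of order two have been used before to count torsion points on theta divisors~\cite{MP,APS}.

\subsubsection*{Remark}
The first inequality of Theorem~\ref{thm-main} is an equality for known surfaces with $p_g=0$, $K^2=1,2,3,4$ and
\[
H_1=\mZ/4,\quad (\mZ/2)^3,\quad (\mZ/2)^2\oplus\mZ/4,\quad (\mZ/2)^3\oplus\mZ/4 .
\]
The last two are due to Keum and Naie. The second inequality is an equality for $K^2=1$, $H_1=\mZ/5$ and for $K^2=2$, $H_1=\mZ/9$. See~\cite[Table~1]{BCP} for all of these.

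For $5\le K^2\le8$, Theorem~\ref{thm-main} gives $|H_1|\le2^{K^2+1}+1$ with five possible exceptions: $(\mZ/3)^4$ for $K^2=5$, $(\mZ/3)^2\oplus\mZ/15$ for $K^2=6$, and $(\mZ/3)^6$, $(\mZ/5)^4$, $(\mZ/23)^2$ for $K^2=8$. Examples with $|H_1|=2^{K^2}$ exist for $K^2=5,6,8$~\cite{BCP,BCF}. We do not determine the exact maximum in this range.

\section{Main construction}

We write line bundles additively, and $\equiv$ denotes numerical equivalence. Let $S$ be as in Theorem~\ref{thm-main}, so that $q(S)=0$. The torsion subgroup $T\subset\Pic(S)$ is the character group of $H_1$. Put $N=|T|$ and $g=K^2+1$. By Riemann--Roch,
\begin{equation}\label{eq-RR}
h^0(K+a)=p_g+1+h^1(K+a)\qquad(a\in T,\ a\ne0).
\end{equation}
There is nothing to prove if $N\le2^g$, so \emph{we assume from now on that $N>2^g$}. The next statement is proved in Section~\ref{sec-eta}.

\begin{proposition}\label{prop-eta}
If $p_g=0$, there is $\eta\in T$ of order $e$ with $h^0(K+\eta)=1$.
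\end{proposition}

If $p_g=0$, fix any such $\eta$ and let $C$ be the unique member of $|K+\eta|$. If $p_g>0$, put $\eta=0$ and let $C$ be a general member of $|K|$. In both cases $C$ is nef and big. Hence it is numerically connected and $H^1(S,a-C)=0$ for all $a\in T$. It follows that $h^0(\cO_C)=1$, that $p_a(C)=g$, and that
\begin{equation}\label{eq-inj}
H^0(C,a)=0\qquad(a\in T,\ a\neq0).
\end{equation}

\begin{proposition}\label{prop-curve}
\textup{(a)} For $A=C-C_{\rm red}$ we have $H^1(\cO_A(C))=0$.

\textup{(b)} There is a line bundle $D$ on $C$ with $\chi(D)=0$ such that, for $a\in T$, we have $H^0(C,D+a)=0$ if and only if $a\in\{0,\eta\}$.
\end{proposition}

\begin{proof}
Suppose that $p_g=0$. Since $H^1(K+\eta)=H^2(\cO_S)=0$, we have $H^1(\cO_C(C))=0$, which gives (a). Put $D=K|_C$. Then $\chi(D)=0$, so $D+\eta=\cO_C(C)$ has no cohomology, and neither has its Serre dual $D$. For $a\ne0,\eta$ the space $H^0(S,K+a)$ is nonzero, and it injects into $H^0(C,D+a)$.

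Suppose that $p_g>0$, and let $Z$ and $M$ be the fixed and moving parts of $C$. Since $A\le Z$, we have $h^0(A)=1$. So $H^2(K-A)\to H^2(K)$ is an isomorphism. Together with $H^1(K)=0$, this gives (a).

Put $L=K|_C$ and $r=p_g-1$. Then $2L=\omega_C$. The space $H^0(L)$ is a quotient of $H^0(K)$ of dimension $r$, and it injects into $H^0(L|_M)$. Hence there are disjoint sets $P$ and $Q$, each consisting of $r$ smooth points of $C$ lying on $M$, with $h^0(L-P)=h^0(L-Q)=0$. By duality $h^0(L+Q)=r$, so $H^0(L+Q)=H^0(L)$. Thus $D=L+Q-P$ has no sections. For $a\ne0$, (\ref{eq-RR}) gives $h^0(D+a)\ge h^0(S,K+a)-r>0$.
\end{proof}

Although $C$ need not move on $S$, it can be smoothed as an abstract curve.

\begin{proposition}\label{prop-smooth}
There is a flat projective family $\mathcal C$ over $R=\mC[[t]]$ with special fiber $C$ and smooth generic fiber.
\end{proposition}

\begin{proof}
Embed $C$ in a projective space $\mP$ so that $H^1(\cO_C(1))=0$. For every curve $X\subset\mP$ near $C$ in the Hilbert scheme we have $H^1(T_\mP|_X)=0$ and an exact sequence
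\[
T_\mP|_X\to N_{X/\mP}\to T^1_X\to0 .
\]
So $H^0(N_{X/\mP})\to H^0(T^1_X)$ is surjective and $H^1(N_{X/\mP})=H^1(T^1_X)$. The sheaf $T^1_C$ surjects onto $\cO_A(C)$ with kernel of finite length. By Proposition~\ref{prop-curve}(a), the Hilbert scheme is smooth at $[C]$.

Let $\mathcal X\to U$ be the universal family over a small smooth connected neighborhood of $[C]$. Locally $\mathcal X$ is a hypersurface in $\mC^2\times U$, with an equation $F=\prod G_i^{m_i}$ whose factors $G_i$ are distinct and irreducible. The annihilator of the nilradical of $\cO_{\mathcal X}$ defines a subscheme $\mathcal A$ with local equation $\prod G_i^{m_i-1}$. It is flat over $U$, because no $G_i$ vanishes identically on a slice $\mC^2\times\{u\}$.

All first partial derivatives of $F$ vanish on $\mathcal A$. Therefore $\mathcal N=T^1_{\mathcal X/U}\otimes\cO_{\mathcal A}$ is a line bundle on $\mathcal A$, and the composition
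\[
T_uU=H^0(N_{X_u/\mP})\to H^0(T^1_{X_u})\to H^0(\mathcal N_u)
\]
is zero. For general $u$ the fiber of $\mathcal X_{\rm red}$ is reduced, so $T^1_{X_u}\to\mathcal N_u$ has kernel of finite length. The composition is then surjective, whence $\chi(\mathcal N_u)\le0$.

On the other hand, the fiber of $\mathcal A$ over $[C]$ is a divisor $A_0$ on $S$ with $0\le A_0<C$. Since $C\equiv K$,
\[
\chi(\mathcal N_u)=\chi(\cO_{A_0}(C))=\tfrac12A_0\cdot(C-A_0).
\]
Numerical connectedness forces $A_0=0$. Hence $\mathcal A$ is empty and the general $X_u$ is reduced. Now $T^1_{X_u}$ has finite length, and the surjectivity of $T_uU\to H^0(T^1_{X_u})$ shows that $\mathcal X$ is smooth along $X_u$. By generic smoothness the general $X_u$ is smooth. We restrict $\mathcal X$ to a general arc through $[C]$.
\end{proof}

After a finite base change, $\mathcal C$ is dominated by a regular model whose special fiber is reduced and nodal, with a dual graph having no loops or multiple edges. Let $\rho:\mathcal C'\to\mathcal C$ be \emph{either} this semistable model \emph{or} the identity, and let $C'$ be the special fiber of $\mathcal C'$. Put $J=\Pic^0(C)$ and $J'=\Pic^0(C')$.

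The determinant of cohomology gives a section $\theta_D$ of a line bundle on $J$, which vanishes at $z$ exactly when $H^0(D+z)\ne0$. A line bundle $E$ on $C'$ with $\chi(E)=0$ gives a section $\theta_E$ on $J'$ in the same way.

\begin{proposition}\label{prop-rank}
There are line bundles $\mathcal P,\mathcal Q$ on $J\times J'$ such that
\[
\Phi(x,y,c)=\theta_D(x-y)\,\theta_E(\rho^*(x+y)+c)
\]
is a section of $p_{13}^*\mathcal P\otimes p_{23}^*\mathcal Q$ on $J\times J\times J'$. For each fixed $c$, it is a sum of at most $2^g$ products of a section in $x$ and a section in $y$.
\end{proposition}

\begin{proof}
Both families have a section, and all their fibers satisfy $h^0(\cO)=1$. So $J$ and $J'$ are the special fibers of smooth algebraic spaces $\mathcal J=\Pic^0_{\mathcal C/R}$ and $\mathcal J'=\Pic^0_{\mathcal C'/R}$, which carry universal bundles~\cite[Chapter~8]{BLR}. Their common generic fiber is the Jacobian of a smooth curve of genus $g$. Line bundles on curves are unobstructed, so $D$ and $E$ lift. Thus $\Phi$ extends to a section of a line bundle $\mathcal M$ on $\mathcal J\times_R\mathcal J\times_R\mathcal J'$. Put
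\[
\mathcal P=\mathcal M|_{y=0},\qquad
\mathcal Q=\mathcal M|_{x=0}\otimes(\mathcal M|_{x=y=0})^{-1}.
\]

The bundle $\mathcal M\otimes p_{13}^*\mathcal P^{-1}\otimes p_{23}^*\mathcal Q^{-1}$ is trivial on $x=0$ and on $y=0$. On the generic fiber it is also trivial on $c=0$. Indeed, $\theta_D$ and $\theta_E$ define the same principal polarization, so the bilinear terms coming from $x-y$ and $x+y$ cancel. By the theorem of the cube, the bundle is trivial on the generic fiber. The total space is regular and its special fiber is an integral principal divisor, so the bundle is trivial.

Now lift $c$ and finitely many points $x_i,y_j\in J$ to $R$-points. On the generic fiber, $\mathcal P_c$ is twice a principal polarization, so its space of sections has dimension $2^g$. Hence the matrix $(\Phi(x_i,y_j,c))$ has rank at most $2^g$ over the fraction field of $R$, and therefore also modulo $t$. Cramer's rule, applied to a nonzero minor of maximal size on the special fiber, gives the last assertion.
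\end{proof}

When $e$ is even we need a special choice of $E$.

\begin{proposition}\label{prop-even}
Suppose that $\eta$ has even order and that $\mathcal C'$ is the semistable model. Then there is a line bundle $E$ on $C'$ with $\chi(E)=0$, $H^0(E)\neq0$ and $H^0(E+k\rho^*\eta)=0$ for all odd $k$.
\end{proposition}

\begin{proof}
An element $a\in T$ lifts to a torsion section of $\mathcal J$. If $\rho^*a=0$ in $J'$, this section is zero on the generic fiber, because torsion in $\mathcal J'$ is unramified over $R$. Semicontinuity and (\ref{eq-inj}) then give $a=0$. So $\eta'=\rho^*\eta$ has even order.

We first find the required bundle on a subcurve $Z\subset C'$. If $\eta'$ has even order on some component, let $Z$ be that component. No nonzero translation preserves the theta divisor of $Z$, so a general point of this divisor will do.

Otherwise some odd multiple $m\eta'$ is trivial on every component. It is then a character of even order of the first homology of the dual graph. This homology is generated by cycles without chords, so $m\eta'$ has even order on a subcurve $Z$ which is a cycle of components $X_i$. A general line bundle of degree $g(X_i)$ on $X_i$ has a unique section up to a scalar, and this section is nonzero at the two nodes. Among the gluings of such bundles, which form a $\mC^*$-torsor, exactly one has a section. These gluings are dense in an irreducible divisor $\Theta$ in a component of $\Pic(Z)$ with $\chi=0$. If $k$ is odd, $k\eta'$ cannot preserve $\Theta$, since $km\eta'|_Z$ is a nontrivial element of $\mC^*$. Again a general point of $\Theta$ will do.

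We now add the remaining components $X$ to $Z$ one at a time. At each step we extend $E$ so that $E|_X(-X\cap Z)$ is general of degree $g(X)-1$. This does not change the cohomology of any $E+k\eta'$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm-main}}

If $p_g=0$ and $e$ is even, take $E$ from Proposition~\ref{prop-even}. Otherwise take $\mathcal C'=\mathcal C$ and $E=D$. In both cases $\theta_E\ne0$. Consider the $N\times N$ matrix
\[
M(c)=\bigl(\Phi(x,y,c)\bigr)_{x,y\in T}.
\]
Its rank is at most $2^g$. By Proposition~\ref{prop-curve}(b), its entries with $x-y\notin\{0,\eta\}$ are zero, and for general $c$ all other entries are nonzero.

If $p_g>0$, the matrix is diagonal, so $N\le2^g$. If $p_g=0$, it has one $e\times e$ block for each coset $x_0+\langle\eta\rangle$. Deleting the row and the column of $x_0$ leaves a triangular block with nonzero diagonal. Hence $N-N/e\le2^g$.

Finally let $p_g=0$ and let $e$ be even. The determinant of a block is the section
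\[
\prod_{k\in\mZ/e}\Phi(x_0+k\eta,\,x_0+k\eta,\,c)\;-\prod_{k\in\mZ/e}\Phi(x_0+(k+1)\eta,\,x_0+k\eta,\,c)
\]
of a line bundle on $J'$. At $c=-2\rho^*x_0$ the first product vanishes and the second does not, by Proposition~\ref{prop-even}. So all blocks are invertible for general $c$, and $N\le2^g$. \qed

\section{The choice of $\eta$}\label{sec-eta}

For the rest of the paper $p_g=0$. By (\ref{eq-RR}), Serre duality and Hodge symmetry,
\[
h^0(K+a)=1+h^0(\Omega^1_S\otimes a)\qquad(a\in T,\ a\ne0).
\]
We call $a\neq0$ \emph{special} if $H^0(\Omega^1_S\otimes a)\ne0$.

A surface with $p_g=0$ which is isogenous to a product of unmixed type has $K^2=8$ and $|H_1|\le256$. This follows from the classification in~\cite{BCG} and from~\cite[Table~1]{BCF}. Since $N>2^g$, our surface is not of this kind.

\begin{proposition}\label{prop-pencil}
Let $Y\to S$ be a connected \'etale Galois cover with group $G$, and let $f:Y\to B$ be a $G$-equivariant fibration onto a curve of genus $b$. If $G$ is cyclic, then $b\le1$. If $G$ is an elementary abelian $2$-group, then $b\le5$.
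\end{proposition}

\begin{proof}
Suppose that $b\ge2$. Passing to a quotient of $Y$, we may assume that $G$ acts faithfully on $B$. Then $f$ and $S\to B/G=\mP^1$ have the same general fiber $F$, say of genus $\gamma$. Let $m$ be the least common multiple of the orders of the stabilizers on $B$. Since $Y\to S$ is \'etale, $F\equiv mF_0$ for an integral class $F_0$ on $S$. The number $K\cdot F_0$ is positive and even, so $\gamma-1\ge m$.

We have $|G|=\chi(\cO_Y)\ge(\gamma-1)(b-1)$, with equality only if $f$ is a fiber bundle~\cite[Appendix]{De}. Equality would make $S$ isogenous to a product of unmixed type. Therefore $b-1<|G|/m$.

The stabilizers generate $G$. If $G$ is cyclic, this gives $m=|G|$, a contradiction. If $G$ is an elementary $2$-group and there are $r$ branch points, then $|G|\le2^{r-1}$ and $b-1=|G|(r-4)/4<|G|/2$. So $r\le5$ and $b\le5$.
\end{proof}

We use this with an argument of Beauville~\cite{Be2}. Suppose that both $a$ and $-a$ are special. The wedge product of a form in $H^0(\Omega^1_S\otimes a)$ and a form in $H^0(\Omega^1_S\otimes(-a))$ lies in $H^0(K)=0$. So all these forms are pointwise proportional on the cyclic cover defined by $a$. If they spanned a space of dimension at least $2$, the Castelnuovo--de Franchis theorem would give an equivariant fibration with $b\geq2$. We conclude:
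\begin{equation}\label{eq-pm}
\text{if $a$ and $-a$ are special, then $2a=0$ and $h^0(\Omega^1_S\otimes a)=1$.}
\end{equation}

\subsection*{Proof of Proposition~\ref{prop-eta}}

For $e>2$ the proposition follows from (\ref{eq-pm}). It remains to rule out that $e=2$ and every $a\ne0$ is special. In that case let $Y\to S$ be the cover with group $G=H_1$. Then $H^0(\Omega^1_Y)$ has a basis of eigenforms $\omega_a$, $a\ne0$, and
\[
q(Y)=N-1,\qquad p_g(Y)=2N-2,\qquad K_Y^2=NK^2 .
\]
Since $N\ge2^{g+1}\ge8$, Noether's inequality on $Y$ gives $K^2\ge3$. Hence $N\ge32$.

Call a space of $1$-forms isotropic if all its wedge products vanish. By the Castelnuovo--de Franchis theorem and Proposition~\ref{prop-pencil},
\begin{equation}\label{eq-iso}
\text{a $G$-invariant isotropic subspace of $H^0(\Omega^1_Y)$ has dimension at most $5$.}
\end{equation}

\smallskip
\emph{Case $K^2\le6$.} We examine the canonical map $Y\dashrightarrow\mP^n$, where $n=2N-3$. If it is birational, the Castelnuovo inequality $K_Y^2\ge3p_g+q-7$ of~\cite{De} gives $N\le14$, which is false.

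If it has degree $2$, its image has degree at most $3N<2n-2$, and so is birationally ruled~\cite[Lemme~1.4]{Be1}. The covering involution commutes with $G$ and has no nonzero invariant $2$-form. Both of its eigenspaces in $H^0(\Omega^1_Y)$ are therefore isotropic, contrary to (\ref{eq-iso}).

Otherwise the image is a curve, or a surface of degree at most $2N<\frac43(n-2)$. For $n>9$, a nondegenerate surface of such a degree is ruled by lines~\cite{Re,Xi}. In both cases $Y$ has a pencil such that $H^0(K_Y)$ restricts to a space of dimension at most $2$ on the general member $F$. By (\ref{eq-iso}) there are $1$-forms with $\omega\wedge\omega'\neq0$. The forms whose products with both $\omega$ and $\omega'$ vanish on $F$ make up a subspace of codimension at most $4$. These forms vanish along $F$, so they come from the base of the pencil, and the subspace is isotropic. Any two of its $G$-translates intersect nontrivially, so their sum is isotropic as well. This contradicts (\ref{eq-iso}).

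\smallskip
\emph{Case $K^2\ge7$.} Now $b_2(S)\le3$. The form $\langle\xi,\zeta\rangle=\int_Y\xi\wedge\bar\zeta$ is positive definite on $H^{2,0}(Y)$. It is negative definite on each eigenspace of $H^{1,1}(Y)$ with nontrivial character. Put
\[
p_{ab}=\omega_a\wedge\omega_b,\qquad d_{ab}=\|p_{ab}\|,\qquad
\alpha_a=[\sqrt{-1}\,\omega_a\wedge\bar\omega_a]\in H^2(Y;\mR)^G .
\]
Then $\alpha_a\cdot\alpha_b=d_{ab}^2$. The $\alpha_a$ lie on the boundary of the positive cone, and by (\ref{eq-iso}) at most five of them lie on one ray. So $\sum_a\log(\alpha_a\cdot h)$ attains a minimum on the positive sheet of $h^2=1$, at the usual conformal barycenter $h$. Rescale the $\omega_a$ so that $\alpha_a\cdot h=1$. Then $\sum\alpha_a=(N-1)h$. Summing over unordered pairs, we get
\begin{equation}\label{eq-bary}
d_{ab}^2\le2,\qquad \sum d_{ab}^2=\tfrac12(N-1)^2 .
\end{equation}
The points $\alpha_a-h$ lie on a circle, and the $d_{ab}$ are proportional to their distances.

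Let $a,b,c,d$ be distinct nonzero elements with sum zero. Label them so that $P=d_{ab}d_{cd}$ is the smallest of the three products $d_{ab}d_{cd}$, $d_{ac}d_{bd}$, $d_{ad}d_{bc}$. By Ptolemy's theorem one of these products is the sum of the other two, so the sum of their squares is at least $6P^2$. The classes of $\omega_c\wedge\bar\omega_d$ and $\omega_d\wedge\bar\omega_c$ are orthogonal, and they lie in the same negative definite eigenspace as $\omega_a\wedge\bar\omega_b$. Bessel's inequality gives
\[
|\langle p_{ad},p_{bc}\rangle|^2+|\langle p_{ac},p_{bd}\rangle|^2\le P^2 .
\]
Also $|\langle p_{ab},p_{cd}\rangle|^2\le P^2$. So the sum of these three squared inner products is at most one third of the sum of the three squared products.

For $\sigma\ne0$, let $i$ and $j$ run over the unordered pairs of nonzero elements with sum $\sigma$, and put $t_\sigma=\sum_id_i^2$. The $p_i$ lie in the plane $H^0(K+\sigma)$, so their Gram matrix has rank at most $2$. Therefore
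\[
\frac12\sum_\sigma t_\sigma^2\le\sum_\sigma\sum_{i,j}|\langle p_i,p_j\rangle|^2
\le\sum d_{ab}^4+\frac13\Bigl(\sum_\sigma t_\sigma^2-\sum d_{ab}^4\Bigr).
\]
That is, $\sum t_\sigma^2\le4\sum d_{ab}^4$. By (\ref{eq-bary}), the left side is at least $(N-1)^3/4$ and the right side is at most $4(N-1)^2$. Thus $N\le17$, a contradiction. \qed

\section{The cases $K^2=3$ and $K^2=4$}

Let $K^2\le4$ and write $N=me$. By Theorem~\ref{thm-main}, $N$ is odd and $m(e-1)\le2^g$. Every prime factor of $m$ divides $e$. It follows that $N=2^g+1$. In view of the examples listed at the beginning, Theorem~\ref{thm-sharp} is proved once we exclude
\[
K^2=3,\ T=\mZ/17\mZ\qquad\text{and}\qquad K^2=4,\ T=\mZ/33\mZ .
\]
Assume that one of these occurs. We use two standard facts. First, a nonzero effective nef divisor $Q$ has $K\cdot Q\ge2$, and equality implies $Q^2=0$; this follows from the index theorem and parity. Second, if a pencil with irreducible general member has $r$ members divisible by an integer $\mu$, then $T$ contains $(\mZ/\mu\mZ)^{r-1}$.

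\begin{proposition}
No element of $T$ is special.
\end{proposition}

\begin{proof}
Let $Y$ be the cyclic cover defined by a special element. If its degree is $11$, $17$ or $33$, then $H^1(Y;\mQ)$ contains a faithful irreducible representation, so $q(Y)\ge5$. A minimal surface of general type and of maximal Albanese dimension has $K^2\ge4\chi$~\cite{Pa}, with equality only if $q=2$~\cite{BPS}. So the Albanese image of $Y$ is a curve, contrary to Proposition~\ref{prop-pencil}.

If the degree is $3$, then by (\ref{eq-pm}) the group acts on $H^0(\Omega^1_Y)$ by scalars. So the Albanese variety is a power of the elliptic curve with $j=0$, and it has an equivariant projection to this curve. By Proposition~\ref{prop-pencil}, the Stein factorization is a fibration of $Y$ over an elliptic curve. The group has three fixed points on this curve, so $(\mZ/3\mZ)^2\subset T$, a contradiction.
\end{proof}

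Thus $H^0(K+a)$ is spanned by one section $s_a$ for each $a\ne0$. Let $C_a$ be its divisor. For a generator $\eta$ of $T$, put
\[
\ell_a=s_as_{\eta-a}\in H^0(2K+\eta)\quad(a\ne0,\eta),\qquad \ell_0=\ell_\eta=0 .
\]
We call $\eta$ \emph{good} if nonzero $\ell_a$ and $\ell_b$ are proportional only when $b\in\{a,\eta-a\}$.

\begin{proposition}\label{prop-good}
If $K^2=3$, every generator is good. If $K^2=4$, some generator is good.
\end{proposition}

\begin{proof}
Suppose that $C_a+C_{\eta-a}=C_b+C_{\eta-b}$ with $b\ne a,\eta-a$. Write $C_a-C_b=Q_1-Q_1'$ and $C_a-C_{\eta-b}=Q_2-Q_2'$, where $Q_i$ and $Q_i'$ are effective without common components. Then
\[
C_a=Q_1+Q_2+P,\qquad C_{\eta-a}=Q_1'+Q_2'+P
\]
for some $P\ge0$. The divisors $Q_i\equiv Q_i'$ are nonzero and nef. Hence $K^2=4$, $K\cdot Q_i=2$, $Q_i^2=0$, and $P$ consists of $(-2)$-curves.

The disjoint divisors $Q_i$ and $Q_i'$ differ by a nonzero torsion class, so $\mu Q_i$ and $\mu Q_i'$ are fibers of a fibration for some $\mu>1$. As $T$ is cyclic, there is no third fiber of multiplicity $\mu$. Thus the numerical classes of $Q_1$ and $Q_2$ determine $Q_1+Q_1'$, $Q_2+Q_2'$ and $P$. Hence they determine $\eta$.

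We count these pairs of classes. To a nef class $Q$ with $Q^2=0$ and $K\cdot Q=2$ associate $v=2Q-K$. It lies in the negative definite lattice $K^\perp$ of rank $5$. All such vectors have square $-4$ and products divisible by $4$, so they lie on at most five orthogonal lines. For a pair as above, $v_1+v_2\equiv-2P$. If $P\ne0$, then $P\cdot v_i>0$, so $-v_i$ does not come from a nef class. Consequently the two lines, which may coincide, determine the pair. So there are at most $15$ pairs, while $\mZ/33\mZ$ has $20$ generators.
\end{proof}

Since $N=2^g+1$, there is no room to spare in Proposition~\ref{prop-rank}. This forces linear relations among the $\ell_a$.

\begin{proposition}\label{prop-plane}
If $\eta$ is a good generator, the $\ell_a$ span a space of dimension $2$.
\end{proposition}

\begin{proof}
Identify $T$ with $\mZ/(2k+1)\mZ$ so that $\eta=1$; here $2k=2^g$. Let $C=C_1$ and $D=K|_C$. The cotangent space of $J$ is $H^0(\omega_C)=H^0(S,2K+\eta)$. For $a\ne0,1$, the spaces $H^0(D+a)$ and $H^0(\omega_C-D-a)$ are spanned by $s_a$ and $s_{1-a}$. So the differential of $\theta_D$ at $a$ is a nonzero multiple of $\ell_a$.

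Let $L_i$ be the span of $\ell_i$ and $\ell_{i+1}$. Then $L_{-i}=L_i$, $L_1=\mC\ell_2$, and $\dim L_i=2$ for $2\le i\le k$. We claim that, for $a,b\notin\{0,1\}$ with $b\ne a,1-a$,
\begin{equation}\label{eq-wedge}
\ell_a(u)\ell_b(v)=\ell_a(v)\ell_b(u)\qquad
(u\in L_{a+b-1}^\perp,\ v\in L_{b-a}^\perp).
\end{equation}

Apply Proposition~\ref{prop-rank} with $\mathcal C'=\mathcal C$, $E=D$ and $c=0$. In local trivializations near the points of $T$, we can write $\theta_D(x-y)\theta_D(x+y)$, up to a unit, as $\langle w_x,\lambda_y\rangle$. Here $w_x\in\mC^{2k}$ and $\lambda_y\in(\mC^{2k})^*$ depend holomorphically on $x$ and $y$.

Take $x,y\in T$ with $1\le x\le k+1$ and $0\le y\le k$. Then $\langle w_x,\lambda_y\rangle\ne0$ exactly for $(x,y)=(1,0)$ and $(k+1,k)$. For all other pairs, $\langle\partial_uw_x,\lambda_y\rangle$ and $\langle w_x,\partial_u\lambda_y\rangle$ are nonzero multiples of $\ell_{x+y}(u)$ if $x-y\in\{0,1\}$, and they are zero otherwise. This triangular pattern shows that $w_1,\dots,w_{k+1}$ are independent, and that $\lambda_0,\dots,\lambda_k$ are independent. Hence the common kernel of the $\lambda_y$ has dimension $k-1$, and it is spanned by $w_2,\dots,w_k$.

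Write $a=x-y$ and $b=x+y$. The claim is invariant under $x\mapsto1-x$ and under $y\mapsto-y$, so we may assume $1\le x,y\le k$. For $u\in L_{2x-1}^\perp$, the vector $\partial_uw_x$, corrected by a multiple of $w_1$ if $x=1$, lies in the common kernel. For $v\in L_{2y}^\perp$, the covector $\partial_v\lambda_y$, corrected by a multiple of $\lambda_k$ if $y=k$, kills $w_1,\dots,w_{k+1}$. So these two pair to zero. Both theta factors vanish at $(x,y)$, so the pairing is a nonzero multiple of $\ell_a(u)\ell_b(v)-\ell_a(v)\ell_b(u)$. This proves (\ref{eq-wedge}).

Call $i\in\{2,\dots,k\}$ \emph{bad} if $\ell_2\notin L_i$. For bad $i$, equation (\ref{eq-wedge}) with $(a,b)=(i,i+1)$ gives $L_i=L_{2i}$. So the bad indices form a union of orbits of doubling modulo sign, $L_i$ is constant on each of these orbits, and no power of $2$ is bad. If neither $i$ nor $i+1$ is bad, then $L_i=L_{i+1}$, since both contain $\ell_2$ and $\ell_{i+1}$.

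For $N=17$ the only other orbit is $\{3,5,6,7\}$. If it were bad, $L_3=L_5$ would contain $\ell_4$ and $\ell_5$, so it would equal $L_4$, which is impossible. Hence $L_2=\dots=L_8$.

For $N=33$ the other orbits are $\{3,6,9,12,15\}$, $\{5,7,10,13,14\}$ and $\{11\}$. If $5$ were bad, $L_5=L_7$ would equal $L_6$, hence $L_3$, and hence $L_4$, which is impossible. So $5$ is not bad and $L_4=L_5$. If $3$ were bad, $L_3=L_6$ would contain $\ell_4$ and $\ell_6$, so again it would equal $L_4$. Therefore $L_2=\dots=L_{10}$ and $L_{12}=\dots=L_{16}$. Finally, (\ref{eq-wedge}) with $(a,b)=(3,12)$ reads $\ell_3(u)\ell_{12}(v)=0$ for $u\in L_{14}^\perp$ and $v\in L_9^\perp$. So $\ell_3\in L_{14}$ or $\ell_{12}\in L_9$. The two planes also share $\ell_2$, so they coincide.
\end{proof}

\subsection*{Proof of $H_1\ne\mZ/17\mZ$}

Let $Y\to S$ be the cover of degree $17$. It is regular, and the $s_a$ form a basis of $H^0(K_Y)$. By Propositions~\ref{prop-good} and~\ref{prop-plane}, their products span a space of dimension at most $16\cdot2+h^0(2K)=36$. On a nondegenerate surface in $\mP^{15}$, quadrics cut out a space of dimension at least $16+15+14=45$, as one sees by taking two hyperplane sections.

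So $|K_Y|$ is composed with a rational pencil. Diagonalizing the group action on this pencil, we find that the $s_a$ are, up to scalars, the monomials $z\,u^iv^{15-i}$, where $z$ defines the fixed part. The relation $(zu^2v^{13})(zv^{15})=(zuv^{14})^2$ contradicts Proposition~\ref{prop-good}. \qed

\subsection*{Proof of $H_1\ne\mZ/33\mZ$}

Let $\eta$ be a good generator. By Proposition~\ref{prop-plane}, one pencil in $|2K+\eta|$ contains $2C_{\eta/2}$ and fifteen further distinct members $C_a+C_{\eta-a}$. Let $Z$ be its fixed part. Its moving part is composed with a rational pencil $\Lambda$ whose general member $F$ is irreducible, and $K\cdot Z+K\cdot F\le8$.

Call a member of $\Lambda$ \emph{exceptional} if it is a multiple divisor or contains a component of $Z$. A multiple member has multiplicity at most $4$. Even and triple members cannot coexist, since that would give $K\cdot F\ge12$. As $T$ is cyclic of odd order, there are at most two multiple members. Moreover $Z$ has at most $K\cdot Z$ components of positive canonical degree, and at most $b_2(S)-1=5$ others. So the number of exceptional members is at most $7+K\cdot Z\le15-K\cdot F$.

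All members of the original pencil listed above cut out the same divisor on the normalization of a general $F$. This divisor is also cut out by $2C_{\eta/2}$, so its support has at most $K\cdot F$ points. The fifteen divisors $\Delta_a=C_a-C_{\eta-a}$ restrict to divisors of degree zero supported on these points. Hence the integral relations among the restrictions have rank at least $16-K\cdot F$, and at least this many indices occur in some relation. We can therefore choose a relation $(k_a)$ and an index $b$ with $k_b\neq0$ such that $C_b+C_{\eta-b}-Z$ contains a member $F_0$ of $\Lambda$ which is not exceptional.

The divisor $33\sum k_a\Delta_a$ is the divisor of a rational function which is constant on the general $F$. So it is a combination of members of $\Lambda$. No component of $F_0$ occurs in $\Delta_a$ for $a\ne b$. Hence, along the components of $F_0$, both $C_b-C_{\eta-b}$ and $C_b+C_{\eta-b}$ are rational multiples of $F_0$. The same is then true of $C_b$ and $C_{\eta-b}$. Their coefficients are nonnegative integers, because $F_0$ is not multiple, and they are not both zero. So one of $C_b$ and $C_{\eta-b}$ contains $F_0$ and therefore moves. This contradicts $h^0(K+a)=1$ for all $a\neq0$, and completes the proof of Theorem~\ref{thm-sharp}. \qed

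\end{document}
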